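\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ones}{\mathbf{1}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tO}{\widetilde{O}}

\title{Accelerating Policy Optimization:\\ $\tO\bigl(1/\sqrt{1-\gamma}\bigr)$ Policy Evaluations Suffice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study finite discounted Markov decision problems that can be accessed only by submitting a policy and receiving its exact $Q$-function. Policy iteration, natural policy gradient and policy mirror descent all use this oracle. Their best worst-case rate is $\gamma^k$, and no step-size schedule improves it. We show that the oracle itself permits acceleration: a randomized method finds a policy that is $\epsilon$-optimal at every state with $\tO\bigl((1-\gamma)^{-1/2}\bigr)\log(1/\epsilon)$ evaluations. The numbers of states and actions enter only through logarithms, and no mismatch coefficient, mixing condition or regularizer is involved. We first obtain the square-root dependence for one-step Bellman backups, which may be inexact. We then show how to simulate a backup by polylogarithmically many policy evaluations. Finally, we prove that with policy evaluations of only inverse-polynomial accuracy, no method can be accelerated by more than logarithmic factors.
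\end{abstract}

\section{Introduction}

A discounted Markov decision problem (DMDP) consists of finite sets $\cS$ and $\cA$ of states and actions, transition probabilities $P(s'|s,a)$, costs $R_{s,a}\in[0,1]$, and a discount factor $\gamma\in[0,1)$. A policy $\pi\in\Pi:=\Delta(\cA)^{|\cS|}$ assigns a distribution $\pi_s$ over actions to each state. Its value function and $Q$-function are determined by
\[
V_s(\pi)=\langle \pi_s,Q_s(\pi)\rangle,\qquad
Q_{s,a}(\pi)=R_{s,a}+\gamma\sum_{s'}P(s'|s,a)V_{s'}(\pi).
\]
Some policy minimizes all components of $V$ at once, and we denote its value by $V^\star$. We call $\pi$ \emph{$\epsilon$-optimal} if $\|V(\pi)-V^\star\|_\infty\le\epsilon$. Throughout, we assume $|\cA|\ge2$ and write
\[
n=|\cS|,\qquad m=|\cS||\cA|,\qquad H=\max\{4,\,1/(1-\gamma)\}.
\]

The policy gradient equals the $Q$-function up to a weight at each state. Removing these weights leads to \emph{policy mirror descent} (PMD),
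\begin{equation}\label{eqn:pmd}
\pi^{(k+1)}_s=\operatorname*{arg\,min}_{p\in\Delta(\cA)}
\Bigl\{\eta_k\bigl\langle Q_s(\pi^{(k)}),p\bigr\rangle+D\bigl(p,\pi^{(k)}_s\bigr)\Bigr\},
\end{equation}
where $D$ is a Bregman divergence. The Kullback--Leibler divergence gives the natural policy gradient method \citep{Kakade2001}, and $\eta_k=\infty$ gives policy iteration. All these methods learn about the problem only through the \emph{policy evaluation oracle} $\pi\mapsto Q(\pi)$, and their best guarantees require of order $H\log(1/\epsilon)$ queries.

The horizon $H$ thus plays the role of a condition number. In smooth convex optimization, a better use of the same gradient oracle replaces the condition number by its square root. This paper asks whether policy optimization admits such a speedup on \emph{every} DMDP.

\subsection{Previous Work}

\citet{Agarwal2021} proved a dimension-free $O(1/k)$ rate for natural policy gradient, and \citet{Cen2022} and \citet{Lan2023} obtained linear rates through regularization. \citet{Xiao2022} showed that geometrically increasing step sizes suffice for~\eqref{eqn:pmd} to converge linearly. His complexity is $O(H\log(H/\epsilon))$ times a distribution mismatch coefficient, and he observed that none of the regularized rates is better than $\gamma^k$. The coefficient was removed by \citet{Johnson2023}, using adaptive step sizes, and by \citet{JuLan2024}.

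There is considerable evidence that $\gamma^k$ is a barrier. \citet{Johnson2023} proved that no step sizes let PMD beat it during the first $\Omega(n)$ iterations. Policy iteration can take exponentially many steps for $\gamma$ near one, even with deterministic transitions \citep{ZhongYe2026}. A weaker-looking oracle is the one-step \emph{Bellman backup} $v\mapsto R+\gamma Pv$, used by value iteration and by temporal-difference variants of PMD \citep{Liu2025,JiaLan2026}. \citet{Goyal2023} and \citet{LeeRyu2023} proved that methods confined to the span of past Bellman residuals cannot improve the order $H$. PMD with $h$-step lookahead contracts by $\gamma^h$ per iteration \citep{Protopapas2024}, but the lookahead requires additional access to the transitions.

The closest work to ours is that of \citet{Jin2025}. They assume both backups and a simulator of the transitions. By reusing samples, they solve a DMDP with $\tO(H/h)$ backups and $\tO(h^2)$ samples per state-action pair, for any $h\le H$. These two quantities balance at $H^{2/3}$. To our knowledge, without a simulator no bound $H^{1-c}\operatorname{polylog}(m)$ with $c>0$ was known for either oracle.

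\subsection{Contributions and Outline}

Section~\ref{sec:prelim} fixes notation and collects standard facts.

In Section~\ref{sec:backup}, we show that $\tO(\sqrt H)$ Bellman backups of inverse-polynomial accuracy suffice (Theorem~\ref{thm:backup}). Backups of random vectors reveal a random successor of every state-action pair. With $\tO(h)$ such successors per pair, collected once, a few backups do the work of $h$ steps of value iteration. We take $h\approx\sqrt H$.

Section~\ref{sec:exact} contains the main result (Theorem~\ref{thm:main}). It gives a randomized method that, after $k$ exact policy evaluations, holds a policy with
\[
\E\,\bigl\|V(\pi^{(k)})-V^\star\bigr\|_\infty
\le\frac{2}{1-\gamma}\exp\left(-\frac{k}{\sqrt H\,\operatorname{polylog}(mH)}\right).
\]
The difficulty is that policy evaluation exposes the transitions only through a resolvent, which mixes the next step with the following $H$ steps. We invert this resolvent by learning a chain of preconditioners for shorter and shorter horizons.

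In Section~\ref{sec:inexact}, we show that high accuracy of the policy evaluations is necessary for any such result. Section~\ref{sec:conclusion} discusses limitations.

\section{Preliminaries on DMDP}\label{sec:prelim}

We write $\|\cdot\|$ for the infinity norm and its induced matrix norm, and $\be_s$ for a coordinate vector. Inequalities and squares of vectors are componentwise. A vector indexed by states is repeated over actions when added to one indexed by state-action pairs. The letter $C$ denotes absolute constants. We count oracle queries and assume exact real arithmetic.

\subsection{Models and Subsolutions}

A \emph{model with horizon $H$} is a pair $(c,K)$. Here $c$ is a real vector indexed by at most $m$ state-action pairs, and $K$ is a nonnegative matrix from pairs to states with row sums at most $1-1/H$. A DMDP is the model $(R,\gamma P)$. The Bellman operator $(\cT v)_s=\min_a(c+Kv)_{s,a}$ is a monotone contraction, and its fixed point $v^\star$ is the optimal value. We call $v$ a \emph{subsolution} if $v\le\cT v$. We use the following standard facts \citep[Chapter~6]{Puterman1994}.
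\begin{itemize}
\item[(F1)] Every subsolution satisfies $v\le v^\star$.
\item[(F2)] Lowering each cost by an amount in $[0,x]$ lowers each entry of $v^\star$ by an amount in $[0,Hx]$.
\item[(F3)] Replacing $c$ by $c+Kv-v$ subtracts $v$ from the value of every policy.
\item[(F4)] If $\|q-(c+Kv^\star)\|\le x$, then a policy minimizing $q$ at each state is $2Hx$-optimal.
\end{itemize}

\subsection{Products and Draws}

A \emph{$\tau$-product} for a matrix $W$ is a fixed map, not necessarily linear, that takes any $v$ to a vector $y$ with $\|y-Wv\|\le\tau\|v\|$.

Suppose $W$ is nonnegative with row sums at most one. Add a column $\partial$ holding the missing mass, and call the resulting stochastic matrix $\overline W$. Vectors indexed by states are extended by zero at $\partial$ unless stated otherwise. A \emph{draw} from $W$ is a random list containing one column index for each row, such that the index for row $i$ has distribution $\overline W_i$. The indices for different rows may be arbitrarily dependent.

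\section{Acceleration with Bellman Backups}\label{sec:backup}

\begin{theorem}\label{thm:backup}
Let $(c,K)$ be a model with horizon $H\ge4$, where $c$ is known, $c\ge-\ones$, and $\min_a c_{s,a}\le0$ for every $s$. Let $\epsilon,\delta\in(0,1/2]$ and $\Lambda=\log\frac{mH}{\epsilon\delta}$. There is a randomized method that makes $O(\sqrt H\,\Lambda^8)$ calls to a $\tau$-product for $K$, with $\tau=e^{-C\Lambda}$, and returns an $\epsilon$-optimal policy with probability at least $1-\delta$.
\end{theorem}

The theorem applies to any DMDP with $c=R-\ones$ and $K=\gamma P$. Its proof needs two lemmas.

\subsection{An Interlude on Sampling from Products}

The construction below is a variant of precision sampling and perfect sampling from data streams \citep{Andoni2011,Jayaram2018}. We need it for all rows at once and with inexact measurements, so we give a proof.

\begin{lemma}\label{lem:draw}
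Let $W$ be nonnegative, with at most $m$ rows and columns and with row sums at most one. Let $\delta\in(0,1/2]$ and $\tau\le(\delta/m)^C$. There is a procedure that makes $O(\log^3(m/\delta))$ calls to a $\tau$-product for $W$ and, with probability at least $1-\delta$, returns a draw from $W$. The draw in question depends only on $W$ and on fresh randomness.
\end{lemma}

\begin{proof}
For $v=(v',v_\partial)$ we have $\overline Wv=W(v'-v_\partial\ones)+v_\partial\ones$, so a $2\tau$-product for $\overline W$ is available. Let $\theta$ be a small parameter, and set $X=\theta^{-3}$ and $\ell=\lceil\log_2((2mX)^2/\theta)\rceil$.

\emph{One trial.} For each column $t$, generate an independent unit-rate Poisson process on $(0,X]$. A point $p$ has a position $x_p$, a column $t(p)$, and an independent uniform signature $\sigma_p\in\{\pm1\}^\ell$. For $j=1,\ldots,\ell$, take $\zeta_j$ uniform on $[-1,1]$ and apply the product to the vector
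\[
v^j_t=\sum_{p:\,t(p)=t}\sigma_{p,j}/x_p .
\]
Row $i$ records the signs of the $\ell$ computed values of $(\overline Wv^j)_i+\zeta_j$. If exactly one point has this signature, the row reports the column of that point.

\emph{An ideal trial.} Fix a row $w=\overline W_i$. Call $p$ \emph{near} if $y_p:=x_p/w_{t(p)}\le X$, and \emph{far} otherwise. By superposition, the values $y_p$ of the near points form a unit-rate Poisson process on $(0,X]$. Their columns are i.i.d.\ with law $w$, independently of the $y_p$, the signatures and $\zeta$. Define
\[
z_j=\zeta_j+\sum_{p\ \mathrm{near}}\sigma_{p,j}/y_p .
\]
The ideal trial reports the column of the near point with signature $\operatorname{sign}(z)$ and least $y_p$, if there is one. This rule does not look at columns, so a report has law exactly $w$.

A report certainly occurs if there is exactly one $y_p$ in $(0,1]$, it is at most $a:=1/(2+2\log X)$, and $\sum_{1<y_p\le X}1/y_p\le2\log X$. The last sum has mean $\log X$. Hence a report occurs with probability at least $a/(2e)$.

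\emph{The two trials agree.} The far points contribute to $(\overline Wv^j)_i$ a centered variable of variance
\[
\sum_{t:\,w_t>0}w_t^2\int_{Xw_t}^X\frac{dx}{x^2}\le\frac1X .
\]
It exceeds $\theta$ in absolute value with probability at most $\theta$. Because of $\zeta_j$, we have $|z_j|\le2\theta$ with probability at most $2\theta$. Except with probability $2\theta$, there are at most $2mX/\theta$ points and all positions exceed $\theta/(2m)$. Then $\|v^j\|\le4m^2X/\theta^2$, so the product errs by at most $\theta$ if $\tau\le\theta^3/(8m^2X)$. Outside these events, the recorded signs are $\operatorname{sign}(z)$.

The signatures of far points are independent of $z$. So the probability that two points share a signature, or that a far point has signature $\operatorname{sign}(z)$, is at most $(2mX)^22^{-\ell}\le\theta$. Altogether, the two trials differ with probability at most $6\ell\theta$.

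\emph{Repetition.} Run $r=\lceil(2e/a)\log(2m/\delta)\rceil$ independent trials, and keep the first report of each row. Define the draw to consist of the first ideal reports, completed by an independent sample for any row that has none. Each row then has the correct law. The output differs from the draw with probability at most $\delta/2+6\ell\theta rm$. This is at most $\delta$ when $\theta$ is a sufficiently large constant power of $\delta/m$. The number of products is $r\ell=O(\log^3(m/\delta))$.
\end{proof}

\subsection{Halving the Error with Few Draws}

All rows of a draw share the same randomness, so we cannot treat a set of draws as an empirical model with independent rows. Instead, the next routine uses each draw only once. It combines monotone lower estimates \citep{Sidford2018}, truncated steps \citep{Jin2024} and dyadic partial sums \citep{Dwork2010}. The analysis applies a total-variance argument in the spirit of \citet{Azar2013} to differences of subsolutions.

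\begin{lemma}\label{lem:halve}
Let $(c,W)$ be a model with horizon $h\ge2$, where $h$ is a power of two. Suppose that $c\ge0$ is known and that the optimal value satisfies $u^\star\le\alpha\ones$ for a known $\alpha>0$. From $O(h\log^3h\,\log(mh/\delta))$ independent draws from $W$, one can compute a vector $u$ that, with probability at least $1-\delta$, is a subsolution satisfying $u^\star-u\le(\alpha/2)\ones$.
\end{lemma}

\begin{proof}
Set $T=2h$, $\eta=\alpha/h$, $J=\log_2T$ and $\kappa=1/(64J)$. We construct $u_0=0,u_1,\ldots,u_T$ with $0\le u_{t+1}-u_t\le\eta\ones$, and return $u_T$.

\emph{The routine.} A \emph{block} is a pair $(b,w)$, where $w\in\{1,2,4,\ldots,T/2\}$ and $b\in[0,T)$ is a multiple of $2w$. Its increment is $d=u_{b+w}-u_b$, with entries in $[0,w\eta]$. The block is \emph{active} at times $b+w\le t<b+2w$. The blocks active at time $t$ correspond to the binary digits of $t$ that equal one, and their increments sum to $u_t$.

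When a block becomes active, take $wN$ fresh pairs of draws, where $N=\lceil3\lambda/\kappa^2\rceil$ and $\lambda=\log(2mT/\delta)$. For a row $i$ and one pair, let $X$ and $X'$ be the values of $d$ at the two sampled columns. Let $f_i$ be the average over the pairs of
\[
Y=X-\frac{\kappa(X-X')^2}{2w\eta},
\]
minus $\kappa\eta$. At time $t$, let $q_t$ be $c$ plus the sum of the vectors $f$ of the active blocks. Define $u_{t+1}(s)$ by clipping $\min_aq_t(s,a)$ to the interval $[u_t(s),u_t(s)+\eta]$. The total number of draws is $JTN$, as claimed.

\emph{Estimation error.} Condition on the earlier draws, and put $\nu=\Var(X)$. Then $\E Y=(Wd)_i-\kappa\nu/(w\eta)$, $\Var(Y)\le3\nu$, and $|Y-\E Y|\le2w\eta$. By Bernstein's inequality, with probability at least $1-2e^{-\lambda}$ the average deviates from $\E Y$ by at most
\[
\sqrt{\frac{6\nu\lambda}{wN}}+\frac{4\eta\lambda}{3N}
\le\frac{\kappa\nu}{w\eta}+\frac{3\eta\lambda}{\kappa N}
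\le\frac{\kappa\nu}{w\eta}+\kappa\eta .
\]
There are fewer than $T$ blocks. So, with probability at least $1-\delta$, all blocks and rows satisfy
\begin{equation}\label{eqn:lcb}
0\le(Wd)_i-f_i\le2\kappa\left(\frac{(Wd^2)_i-(Wd)_i^2}{w\eta}+\eta\right).
\end{equation}
We assume this from now on.

Since $c\ge0$, the vector $u_0$ is a subsolution. If $u_t$ is one, then $q_t\le c+Wu_t$ gives $u_{t+1}\le\cT u_t\le\cT u_{t+1}$. Hence all iterates are subsolutions, and $z_t:=u^\star-u_t$ has entries in $[0,\alpha]$.

\emph{A linear recursion.} We define a square matrix $W_t$ and a vector $g_t\ge0$ row by row.
\begin{itemize}
\item If $u_{t+1}(s)=u_t(s)+\eta$, row $s$ of $W_t$ is $(1-1/h)\be_s^T$ and $g_t(s)=0$.
\item Otherwise $u_{t+1}(s)\ge q_t(s,a)$ for a minimizing action $a$. Then row $s$ of $W_t$ is row $(s,a)$ of $W$, and $g_t(s)=(c+Wu^\star-u^\star)_{s,a}$.
\end{itemize}
Write $\Var_t(d)=W_td^2-(W_td)^2\ge0$. Using $z_t\le h\eta\ones$ in the first case and~\eqref{eqn:lcb} in the second, we get
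\begin{equation}\label{eqn:recursion}
z_{t+1}\le W_tz_t-g_t+2\kappa\sum_{\text{blocks active at }t}\left(\frac{\Var_t(d)}{w\eta}+\eta\ones\right).
\end{equation}
Moreover, for all times $t$ and $b$,
\[
a_{t,b}:=g_t+z_b-W_tz_b\ge0 .
\]
Indeed, entry $s$ equals $z_b(s)/h$ in the first case and $(c+Wu_b-u_b)_{s,a}$ in the second. For the increment of a block $(b,w)$ we have $d-W_td=a_{t,b}-a_{t,b+w}\le a_{t,b}$. Therefore
\begin{equation}\label{eqn:variance}
\Var_t(d)=W_td^2-d^2+(d-W_td)(d+W_td)\le W_td^2-d^2+2w\eta\,a_{t,b}.
\end{equation}

\emph{Summing the variances.} Fix a state $s$. Define row vectors by $\mu_T=\be_s^T$ and $\mu_t=\mu_{t+1}W_t$, and let $G=\sum_{t<T}\mu_{t+1}g_t\ge0$. Summing~\eqref{eqn:variance} over the active times of one block gives
\[
\sum_{t=b+w}^{b+2w-1}\frac{\mu_{t+1}\Var_t(d)}{w\eta}
\le w\eta+2\sum_{t=b}^{b+2w-1}\mu_{t+1}a_{t,b}.
\]
Since $z_b\le z_{b+2w}+2w\eta\ones$, the last sum satisfies
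\[
\sum_{t=b}^{b+2w-1}\mu_{t+1}a_{t,b}
\le\sum_{t=b}^{b+2w-1}\mu_{t+1}g_t+\mu_{b+2w}z_{b+2w}-\mu_bz_b+2w\eta .
\]
These bounds telescope over the $T/(2w)$ blocks of a given width $w$. Thus the terms of width $w$ in the sum in~\eqref{eqn:recursion}, weighted by $\mu_{t+1}$ and added over $t$, total at most
\[
\tfrac12T\eta+2(G+\alpha+T\eta)+\tfrac12T\eta=2G+8\alpha .
\]
There are $J$ widths, so unrolling~\eqref{eqn:recursion} yields
\[
z_T(s)\le(1-1/h)^T\alpha-G+2\kappa J(2G+8\alpha)\le e^{-2}\alpha+\alpha/4\le\alpha/2 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:backup}}

Let $h$ be the power of two in $[\sqrt H,2\sqrt H)$, so that $2\le h\le H$. Put $\beta=1-1/h$ and $W=\beta K$. For a vector $w$, let $S(w)$ be the optimal value of the model
\begin{equation}\label{eqn:sub}
\bigl(c+(1-\beta)Kw,\;W\bigr),
\end{equation}
which has horizon $h$. This splitting of the discount appears in \citet{Efroni2018} and is the outer loop of \citet{Jin2025}. We have $S(v^\star)=v^\star$. With $\bar\gamma=1-1/H$, the map $S$ is a contraction with modulus
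\[
\frac{(1-\beta)\bar\gamma}{1-\beta\bar\gamma}=1-\frac{1-\bar\gamma}{1-\beta\bar\gamma}\le1-\frac{h}{2H}.
\]

We will evaluate $S$ many times with the same draws. Following the sample-reuse principle of \citet{Jin2025}, we make this legitimate by computing each value accurately and hiding the remaining error. We hide it by rounding to a randomly shifted grid \citep{SaksZhou1999}.

\paragraph{The method.}
Set
\[
\omega=\frac{\epsilon}{16H^2},\qquad
k_\star=\Bigl\lceil\frac{2H}{h}\log\frac1\omega\Bigr\rceil,\qquad
\alpha_j=3H\Bigl(\frac34\Bigr)^j,
\]
and let $j_\star=O(\Lambda)$ be the first index with $\alpha_{j_\star}\le\omega\delta/(3mk_\star)$. Use Lemma~\ref{lem:draw} to collect $j_\star$ independent pools of draws from $W$, with total failure probability $\delta/3$. Each pool is large enough for Lemma~\ref{lem:halve} with failure probability $\delta/(3j_\star k_\star)$.

Start with $w_0=0$. For $k=0,\ldots,k_\star-1$, do the following.
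\begin{enumerate}
\item Set $x=-2H\ones$.
\item For $j=0,\ldots,j_\star-1$, use one product to compute an estimate $\widehat A$ of
\[
A=c+K\bigl((1-\beta)w_k+\beta x\bigr)-x .
\]
Put $c'=\max\{0,\widehat A-2H\tau\ones\}$. Apply Lemma~\ref{lem:halve} to $(c',W)$, with bound $\alpha_j$ and pool $j$, and add its output to $x$.
\item Take $\xi_{k,s}$ independent and uniform on $[0,\omega)$. Obtain $w_{k+1}$ by rounding each $x_s$ down to the grid $\xi_{k,s}+\omega\mathbf Z$.
\end{enumerate}
Finally, return a policy that minimizes the computed value of $c+Kw_{k_\star}$ at each state.

The pools cost $j_\star\cdot O(h\Lambda^4)\cdot O(\Lambda^3)$ products, and the loop costs $j_\star k_\star=O(\sqrt H\Lambda^2)$. The total is $O(\sqrt H\Lambda^8)$.

\paragraph{A reference sequence.}
Let $\bar w_0=0$, and let $\bar w_{k+1}$ be the rounding of $S(\bar w_k)$ with the shifts $\xi_k$. This sequence is independent of the pools. The assumptions on $c$ give $-H\ones\le v^\star\le0$. By contraction, $\|\bar w_k-v^\star\|\le H$ for all $k$. Hence $\|\bar w_k\|\le2H$ and $S(\bar w_k)\le H\ones$. Also,
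\[
\|\bar w_{k_\star}-v^\star\|\le H\omega+\frac{2H}{h}\omega\le\frac{\epsilon}{8H}.
\]

\paragraph{The method follows the reference sequence.}
Fix $k$, and consider steps 1 and 2 run on the input $\bar w_k$ with true draws. We claim that, at the start of round $j$, the vector $x$ is a subsolution of~\eqref{eqn:sub} and $S(\bar w_k)-x\le\alpha_j\ones$. This holds for $j=0$, because $-1-2H\bar\gamma\ge-2H$.

Suppose it holds for $j$. Then $A\ge0$, and by (F3) the model $(A,W)$ has optimal value $S(\bar w_k)-x$. The product is applied to a vector of norm at most $2H$, so $A-4H\tau\ones\le c'\le A$. The vector $c'$ is independent of pool $j$, so Lemma~\ref{lem:halve} applies. On its success event, the output $u$ is a subsolution of $(c',W)$ and therefore of $(A,W)$. Thus $x+u$ is a subsolution of~\eqref{eqn:sub}. By (F2),
\[
S(\bar w_k)-x-u\le(\alpha_j/2+4hH\tau)\ones\le\alpha_{j+1}\ones
\]
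when the constant in $\tau=e^{-C\Lambda}$ is large enough.

By a union bound, the claim holds for all $k$ and $j$ except with probability $\delta/3$. The final $x$ then rounds to $\bar w_{k+1}$, unless some coordinate of $S(\bar w_k)$ lies within $\alpha_{j_\star}$ above a grid point. Since $\xi_k$ is independent of $\bar w_k$, this happens for some $k$ with probability at most $mk_\star\alpha_{j_\star}/\omega\le\delta/3$.

So, with probability at least $1-\delta$, induction on $k$ gives $w_k=\bar w_k$ throughout. The last computed vector is then within $\epsilon/(8H)+2H\tau\le\epsilon/(2H)$ of $c+Kv^\star$, and (F4) completes the proof. \qed

\section{Acceleration with Exact Policy Evaluation}\label{sec:exact}

We now return to the oracle of PMD.

\begin{theorem}\label{thm:main}
There is a randomized method that knows only $\cS$, $\cA$ and $\gamma$, and accesses the DMDP only through the oracle $\pi\mapsto Q(\pi)$, with the following guarantee. For every DMDP and every $k\ge0$, the policy $\pi^{(k)}$ held after $k$ queries satisfies
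\[
\E\,\bigl\|V(\pi^{(k)})-V^\star\bigr\|
\le\frac{2}{1-\gamma}\exp\left(-\frac{k}{C\sqrt H\,\log^{15}(mH)}\right).
\]
\end{theorem}

By Markov's inequality, an $\epsilon$-optimal policy is found with probability $1-\delta$ after
\[
O\Bigl(\sqrt H\,\log^{15}(mH)\,\log\frac{H}{\epsilon\delta}\Bigr)
\]
queries. To prove the theorem, we build the product required by Theorem~\ref{thm:backup} out of policy evaluations.

\subsection{Probing a Resolvent}

Our only way to influence the oracle is to change the policy, and this has no effect at states where the action never matters. We first eliminate those states. Let $\cU$ be the set of states $s$ at which $Q_{s,a}(\pi)$ does not depend on $a$ for any $\pi\in\Pi$, and let $\cC=\cS\setminus\cU$.

Choose $\pi^\circ$ uniformly at random from $\Pi$ and query it. Each difference $Q_{s,a}-Q_{s,a'}$ is a rational function on $\Pi$, so it vanishes either identically or on a null set. Hence, almost surely, all entries of $\pi^\circ$ are positive and $\cC$ is exactly the set of states where $Q_s(\pi^\circ)$ is nonconstant. If $\cC$ is empty, every policy is optimal, so we assume it is not.

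From now on, all policies agree with $\pi^\circ$ on $\cU$. Solving the Bellman equations on $\cU$ expresses $V_\cU(\pi)$ as a fixed affine function of $V_\cC(\pi)$. Its linear part is nonnegative with row sums at most $\gamma$. Substituting it gives
\begin{equation}\label{eqn:reduced}
Q_{s,a}(\pi)=\tilde c_{s,a}+\bigl(KV_\cC(\pi)\bigr)_{s,a},\qquad s\in\cC,\ a\in\cA,
\end{equation}
for an unknown model $(\tilde c,K)$ on $\cC$ with horizon $H$. An optimal policy of this model satisfies the Bellman optimality equations on $\cC$. It satisfies them on $\cU$ by the definition of $\cU$, so it is optimal for the DMDP. Furthermore, $\|V(\pi)-V^\star\|$ is attained on $\cC$. It therefore suffices to solve the reduced model.

Let $M_\pi$ be the square matrix whose row $s$ is $\sum_a\pi_{s,a}K_{(s,a),\cdot}$, and let $M=M_{\pi^\circ}$. Define
\[
b_0=2H-1,\qquad M'=\frac{2H}{b_0}M,\qquad L=I-M',\qquad G(b)=(I+bL)^{-1}.
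\]
The row sums of $M'$ are at most $1-1/b_0$, and $G(b_0)=(I-M)^{-1}/(2H)$. One may think of $G(b)$ as the transition matrix over a random horizon of order $b$.

\begin{lemma}\label{lem:probe}
For any $u\in\R^\cC$ and $\tau_0>0$, one query yields a vector $y$ with $\|y-G(b_0)u\|\le\tau_0\|u\|$, together with the exact value of $Ky$.
\end{lemma}

\begin{proof}
By scaling, assume $\|u\|=1$. For each $s\in\cC$, fix actions $a^+$ and $a^-$ with $g_s:=Q_{s,a^+}(\pi^\circ)-Q_{s,a^-}(\pi^\circ)>0$. Let $g=\min_sg_s$ and $t=g\cdot\min\{\tau_0/H,\min_{s,a}\pi^\circ_{s,a}\}$. Query the policy
\[
\pi_s=\pi^\circ_s+\frac{tu_s}{g_s}(\be_{a^+}-\be_{a^-}),\qquad s\in\cC .
\]
Put $D=V_\cC(\pi)-V_\cC(\pi^\circ)$. Since $\langle\pi_s-\pi_s^\circ,Q_s(\pi^\circ)\rangle=tu_s$, equation~\eqref{eqn:reduced} gives $(I-M_\pi)D=tu$, and so $\|D\|\le Ht$. Also $\|M_\pi-M\|\le2t/g$. Hence $\|(I-M)D-tu\|\le2Ht^2/g$, and $y=D/(2Ht)$ satisfies
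\[
\|y-G(b_0)u\|\le Ht/g\le\tau_0 .
\]
Finally, $Ky=(Q(\pi)-Q(\pi^\circ))/(2Ht)$ on $\cC\times\cA$, again by~\eqref{eqn:reduced}.
\end{proof}

\subsection{Inverting the Resolvent}

To compute $Kv$ by Lemma~\ref{lem:probe}, we need $u\approx G(b_0)^{-1}v$. A direct iteration takes about $H$ queries for each $v$. Instead we shorten the horizon in six stages, each by a factor of about $H^{1/6}$. Each stage is run slowly at first, to obtain draws that then serve as its preconditioner. Chains of sparse approximations are familiar from Laplacian solvers \citep{PengSpielman2014,Cohen2017}. There the matrix is given and its inverse is sought, whereas here the roles are reversed.

\begin{lemma}\label{lem:resolvent}
For $b>0$, the matrix $G(b)$ is nonnegative with row sums at most one, and $\|(I-G(b))^k\|\le\sqrt{nb_0}$ for all $k\ge0$. For $B>1$,
\begin{equation}\label{eqn:identity}
Z:=\frac{I+(B-1)G(b)}{B}\qqu\text{has inverse}\qquad Z^{-1}=B\,I-(B-1)G(b/B).
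\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from $G(b)=(1+b)^{-1}\sum_{k\ge0}(bM'/(1+b))^k$. For~\eqref{eqn:identity}, note that $Z=G(b/B)^{-1}G(b)$ and $I+bL=B\,G(b/B)^{-1}-(B-1)I$.

For the bound on powers, let $d^T=\ones^TL^{-1}$. Then $d\ge\ones$, $\ones^Td\le nb_0$ and $d^TM'\le d^T$. In the inner product with weights $d$, Jensen's inequality gives $\|M'x\|_d^2\le d^TM'x^2\le\|x\|_d^2$. Therefore $\langle x,Lx\rangle_d\ge0$ for all $x$. For $y=G(b)x$ we get
\[
\|x\|_d^2=\|y+bLy\|_d^2\ge\|bLy\|_d^2=\|x-y\|_d^2 .
\]
So $I-G(b)$ is nonexpansive in this norm, and it remains to use $\|x\|\le\|x\|_d\le\sqrt{nb_0}\,\|x\|$.
\end{proof}

The next lemma controls the effect of inexact products on a preconditioned iteration.

\begin{lemma}\label{lem:iterate}
Let $\Gamma\ge4$ and $0<\varrho\le1-1/\Gamma$. Let $Y_0,\ldots,Y_{T-1}$ be known matrices, and put $E_t=I-ZY_t$. Suppose that $\|Z^{-1}\|\le\Gamma$, that $\|ZY_t\|\le\Gamma$ for all $t$, and that
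\[
\|E_{t-1}\cdots E_s\|\le\Gamma\varrho^{\,t-s}\qquad\text{for }0\le s\le t\le T .
\]
If $\varrho^T\le\tau\le\Gamma^{-4}/2$, then $T$ calls to a $\tau$-product for $Z$ give a $\Gamma^7\tau$-product for $Z^{-1}$.
\end{lemma}

\begin{proof}
Given $v$, start from $x_0=0$ and set $x_{t+1}=x_t+Y_t(v-Zx_t-\varepsilon_t)$, where $\varepsilon_t$ is the error of the product. The residuals $r_t=v-Zx_t$ satisfy $r_{t+1}=E_tr_t+ZY_t\varepsilon_t$. With $\bar r=\max_t\|r_t\|$, we have $\|\varepsilon_t\|\le\tau\Gamma(\|v\|+\bar r)$, and therefore
\[
\|r_t\|\le\Gamma\varrho^t\|v\|+\Gamma^4\tau(\|v\|+\bar r).
\]
This implies $\|v\|+\bar r\le3\Gamma\|v\|$. Hence $\|x_T-Z^{-1}v\|\le\Gamma\|r_T\|\le(\Gamma^2+3\Gamma^6)\tau\|v\|\le\Gamma^7\tau\|v\|$.
\end{proof}

\begin{proposition}\label{prop:simulate}
Let $\tau,\delta\in(0,1/2]$ and $\Lambda=\log\frac{mH}{\tau\delta}$. A randomized preprocessing with $O(\sqrt H\,\Lambda^{11})$ queries produces, with probability at least $1-\delta$, a $\tau$-product for $K$. Each call to this product uses $O(\Lambda^7)$ queries.
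\end{proposition}

\begin{proof}
Set
\[
B=\lceil(8H)^{1/6}\rceil,\qquad b_j=b_0/B^j,\qquad G_j=G(b_j),\qquad\Gamma=512\,mH .
\]
Then $B\ge2$, $b_6\le1/4$, and $\Gamma$ bounds each of $n$, $\sqrt{nb_0}$, $2B$ and $B^6$. Let $\tau_0=e^{-C_0\Lambda}$ for a large constant $C_0$, and put $\tau_j=\Gamma^{7j}\tau_0$ and $T=\lceil\log_2(1/\tau_0)\rceil$.

For $j=0,\ldots,6$, we construct a $\tau_j$-product for $G_j$ that uses $T^j$ queries per call. Lemma~\ref{lem:probe} handles $j=0$. For $j\ge1$, let $Z=(I+(B-1)G_{j-1})/B$. We have a $\tau_{j-1}$-product for $Z$, with $\|Z\|\le1$ and $\|Z^{-1}\|\le2B$. By~\eqref{eqn:identity}, a $\tau_j$-product for $Z^{-1}$ gives one for $G_j$.

\emph{A slow product.} Take $Y_t=I$. Then $E_t=(1-1/B)(I-G_{j-1})$, so by Lemma~\ref{lem:resolvent} the hypotheses of Lemma~\ref{lem:iterate} hold with $\varrho=1-1/B$. This gives a $\tau_j$-product for $G_j$ that makes $O(B\Lambda)$ calls to the product for $G_{j-1}$.

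\emph{A fast product.} Use the slow product and Lemma~\ref{lem:draw} to obtain $TN$ independent draws from $G_j$, where $N=\lceil8B^2\log(24m^2T^2/\delta)\rceil$. Allow each draw a failure probability of $\delta/(12TN)$. The accuracy $\tau_j$ is sufficient for this once $C_0$ is large.

Split the draws into $T$ groups of size $N$, and let $\widehat G_t$ be the matrix of empirical frequencies of group $t$, without the column $\partial$. Take $Y_t=B\,I-(B-1)\widehat G_t$. Then $\|ZY_t\|\le2B$, and~\eqref{eqn:identity} gives
\[
E_t=Z(Z^{-1}-Y_t)=(B-1)\,Z\,(\widehat G_t-G_j).
\]
Suppose $r$ is independent of group $t$. By Hoeffding's inequality, a given entry of $(\widehat G_t-G_j)r$ exceeds $\|r\|/(2B)$ in absolute value with probability at most $2e^{-N/(8B^2)}$. If no entry does, then $\|E_tr\|\le\|r\|/2$. Apply this to $r=E_{t-1}\cdots E_s\be_i$ for all $i$ and all $s\le t<T$. With probability at least $1-\delta/12$, we obtain
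\[
\|E_{t-1}\cdots E_s\|\le n\,2^{-(t-s)}\qquad\text{for }0\le s\le t\le T .
\]
This is a bound on matrices, so the same $Y_t$ serve for all later inputs, however these are chosen. Lemma~\ref{lem:iterate} with $\varrho=1/2$ now gives a $\tau_j$-product for $G_j$ that makes $T$ calls to the product for $G_{j-1}$.

The six stages all succeed with probability at least $1-\delta$. Stage $j$ uses
\[
TN\cdot O(\Lambda^3)\cdot O(B\Lambda)\cdot T^{j-1}=O(B^3\Lambda^{11})=O(\sqrt H\Lambda^{11})
\]
queries.

\emph{The product for $K$.} We have $\|G_6^{-1}\|\le3/2$ and $\|I-G_6\|=\|b_6LG_6\|\le1/2$. So Lemma~\ref{lem:iterate}, with $Z=G_6$ and $Y_t=I$, gives a $\Gamma^7\tau_6$-product for $G_6^{-1}$ using $T^7$ queries. Since
\[
G_0^{-1}=I+B^6(G_6^{-1}-I),
\]
from any $v$ we can compute $u$ with $\|u-G_0^{-1}v\|\le\Gamma^{50}\tau_0\|v\|$. In particular $\|u\|\le\Gamma\|v\|$. Applying Lemma~\ref{lem:probe} to $u$ gives the exact value of $Ky$ for a vector $y$ with
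\[
\|y-v\|\le(\Gamma^{50}+\Gamma)\tau_0\|v\|\le\tau\|v\| .
\]
As $\|K\|\le1$, returning $Ky$ is a $\tau$-product for $K$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We work in the reduced model and proceed in epochs, starting from $\pi^\circ$. Write $\operatorname{gap}(\pi)=\|V(\pi)-V^\star\|$.

An epoch begins by querying the current policy $\pi$. Let $A_{s,a}=Q_{s,a}(\pi)-V_s(\pi)$ for $s\in\cC$, and let $\nu=-\min_{s,a}A_{s,a}\ge0$. If $\nu=0$, then $\pi$ is optimal and we stop. Otherwise $\operatorname{gap}(\pi)\ge\nu$, because $V^\star\le\cT V(\pi)$.

The model $(A/\nu,K)$ has known costs that are at least $-1$. At each state the costs average to zero under $\pi$, so their minimum is nonpositive. By~\eqref{eqn:reduced} and (F3), a policy $\sigma$ has value $(V(\sigma)-V(\pi))/\nu$ in this model.

Apply Theorem~\ref{thm:backup} to it with $\epsilon=1/2$ and $\delta=1/8$. Supply the product by Proposition~\ref{prop:simulate}, with failure probability $1/8$ and fresh randomness. Once the preprocessing is fixed, this product is a fixed map, as required. In both results $\Lambda=O(\log(mH))$, so the epoch has a fixed budget of $O(\sqrt H\log^{15}(mH))$ queries. With probability at least $3/4$, it returns a policy $\sigma$ with
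\[
\operatorname{gap}(\sigma)\le\nu/2\le\operatorname{gap}(\pi)/2 .
\]

To guard against failure, query $\sigma$. Let $\pi^+$ follow, at each state, whichever of $\pi$ and $\sigma$ has the smaller value there. The Bellman operator of $\pi^+$ does not increase the vector $\min\{V(\pi),V(\sigma)\}$, so $V(\pi^+)$ is at most this vector. Consequently,
\[
\E\bigl[\operatorname{gap}(\pi^+)\mid\pi\bigr]\le\Bigl(\frac34\cdot\frac12+\frac14\Bigr)\operatorname{gap}(\pi)=\frac58\operatorname{gap}(\pi).
\]
The next epoch starts from $\pi^+$. The initial gap is at most $1/(1-\gamma)$, and counting the epochs completed within $k$ queries gives the stated bound. \qed

\section{Inexact Policy Evaluation}\label{sec:inexact}

Theorem~\ref{thm:backup} tolerates inverse-polynomial errors. In contrast, Lemma~\ref{lem:probe} divides by differences of $Q$-values, which can be exponentially small. We show that this cannot be avoided. Following \citet{Xiao2022}, let the oracle return an arbitrary $\widehat Q$ with $\|\widehat Q-Q(\pi)\|\le\tau$. The hard instance is a combination lock, a standard source of vanishing policy gradients \citep{KakadeLangford2002,Agarwal2021}.

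\begin{proposition}\label{prop:lower}
Let $\bar H=1/(1-\gamma)$ and $0<\tau\le\epsilon$. Let $\ell\ge1$ be an integer with $\bar H\gamma^\ell\ge3\epsilon$, and put $b=\lceil\log(4\ell\bar H/\tau)/\log|\cA|\rceil$. Suppose a randomized method makes $k$ queries and returns an $\epsilon$-optimal policy with probability at least $1/2$, for every DMDP with $\ell+2$ states and every such oracle. Then $k+1>\ell/b$.
\end{proposition}

\begin{proof}
Take an absorbing state $0$ of cost zero, an absorbing trap of cost one, and states $1,\ldots,\ell$ of cost one. At state $j$, a secret action $a_j$ leads to $j-1$, and all other actions lead to the trap. The secrets are independent and uniform. Then
\[
\bar H-V_j(\pi)=\bar H\gamma^j\prod_{i\le j}\pi_{i,a_i}.
\]
Suppose $(k+1)b\le\ell$. Consider the run in which query $t$ is answered by $\bar H$ at the states $j>tb$ and truthfully elsewhere. This answer depends on the secrets only through $a_1,\ldots,a_{tb}$. Let $\pi^{(1)},\ldots,\pi^{(k)}$ be the queries and $\pi^{(k+1)}$ the output, and put
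\[
p_t=\bar H\prod_{(t-1)b<i\le tb}\pi^{(t)}_{i,a_i}.
\]
The policy $\pi^{(t)}$ is independent of the secrets in this product, so $\E p_t=\bar H|\cA|^{-b}\le\tau/(4\ell)$. With probability at least $3/4$, all $p_t$ are at most $\tau$.

On this event every answer has error at most $\tau$. The run therefore coincides with the one under the valid oracle that gives these answers whenever they are admissible and tells the truth otherwise. The output then has $V_\ell\ge\bar H-\tau$, whereas $V^\star_\ell\le\bar H-3\epsilon$. So the method fails with probability at least $3/4$, a contradiction.
\end{proof}

For $\gamma\ge1/2$ and $\epsilon\le\bar H/12$, we may take $\ell=\Theta(H\log(H/\epsilon))$. If $\tau$ is inverse-polynomial in $H/\epsilon$, then even with two actions every method needs $\Omega(H)$ queries. Thus the dependence of inexact PMD on the horizon is optimal up to logarithms. Conversely, at constant $\epsilon$, any method that uses $\tO(\sqrt H)$ queries needs $\widetilde\Omega(\sqrt H)$ bits of accuracy.

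\section{Conclusion and Discussion}\label{sec:conclusion}

The rate $\gamma^k$ is a limitation of policy mirror descent and policy iteration, and not of the information that they receive. With the same exact $Q$-functions, a randomized method reduces the dependence on the horizon from $H$ to $\sqrt H$, up to logarithmic factors, on every finite DMDP. The same holds for Bellman backups, even inexact ones.

These are results on oracle complexity, and we do not propose the method for practical use. It stores $\tO(m\sqrt H)$ sampled transitions, does substantial computation between queries, and carries a high power of $\log(mH)$ that we have not tried to reduce. The improvement is therefore asymptotic in $H$, and it requires $\log m$ to be at most a small power of $H$.

We have not shown that the exponent $1/2$ is optimal. It comes from balancing the $\tO(h)$ queries spent on collecting draws against the $\tO(H/h)$ queries of the outer loop. Whether a smaller exponent is possible remains open. It would also be valuable to know whether a simple randomized modification of~\eqref{eqn:pmd}, with memory $\tO(m)$, achieves the same acceleration.

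\end{document}
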